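\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode,natbib,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cP}{\mathcal P}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\tn}{\tilde\nabla}
\newcommand{\pn}[1]{\|#1\|_{\cP}}
\DeclareMathOperator{\Dem}{Dem}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\clip}{clip}

\title{XGreedy: An Accelerated Parallel Algorithm with Near-Optimal Guarantees for Submodular Maximization over Matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an algorithm that maximizes a monotone submodular function over any matroid on $n$ elements, to within a factor $1-1/e-\eps$, in $O(\eps^{-1/2}\log^2(n/\eps))$ adaptive rounds of value queries. The best previous dependence on the accuracy was $\eps^{-3}$. We also prove that $\Omega(\eps^{-1/2})$ rounds are necessary, already for partition matroids. This determines the adaptive complexity of the problem up to logarithmic factors. Our method carries the acceleration mechanism of UniXGrad over to continuous greedy, although the objective is not concave and has no useful smoothness bound.
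\end{abstract}

\section{Introduction}

Maximizing a monotone submodular function over a matroid is a basic problem of combinatorial optimization. It includes welfare maximization and data summarization with quotas. The continuous greedy algorithm achieves the ratio $1-1/e$ \citep{ccpv}, and no algorithm with polynomially many value queries does better \citep{nw}.

When the objective is expensive to evaluate, one wants to issue queries in parallel. The \emph{adaptive complexity} of \citet{bs} counts the sequential rounds needed when each round may contain polynomially many queries. For matroids, the ratio $1-1/e-\eps$ is achievable in $O(\eps^{-3}\log^2 n)$ rounds \citep{cq,env,brs}. In the last of these works, one logarithm depends on the rank instead of $n$. Even for a cardinality constraint, the published algorithms use $O(\eps^{-2}\log n)$ rounds \citep{brs2,en,fmz}.

Some polynomial dependence on $1/\eps$ is unavoidable. \citet{llv} proved that $\Omega(\min\{\eps^{-1},\eps^{-1/3}\log^{2/3}n\})$ rounds are needed, as long as this quantity is below a small power of $n$. The correct exponent of $1/\eps$ for matroids was thus known only to lie between $1/3$ and $3$.

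This work shows that the exponent is $1/2$.

\paragraph{Contributions and related work}
Our main result, Theorem~\ref{thm:main}, is an algorithm with $O(\eps^{-1/2}\log^2(n/\eps))$ rounds for every matroid. Theorem~\ref{thm:lower} complements it with a lower bound of $\Omega(\eps^{-1/2})$.

The source of the speedup is the idea behind the UniXGrad method of \citet{klbc}; see also \citet{cutkosky}. An optimistic online learner \citep{rs} receives gradients taken at the \emph{aggregate} of its moves. One move barely changes the aggregate, so these gradients are easy to predict, and the negative Bregman term in the regret bound pays for the prediction error. The iterate of continuous greedy is also an aggregate of moves. This suggests that its error after $T$ steps could be $1/T^2$ instead of $1/T$.

The obstacle is that prediction in UniXGrad relies on smoothness. Marginal values of a submodular function can collapse within one step. In a matroid, the replacements for the collapsed elements can then cause further collapses elsewhere. We resolve each step in logarithmically many rounds, using an upper bound on the optimum that improves when marginals collapse (Lemma~\ref{lem:cert}) and a monotone search for replacements. The cost of the search is charged to the same negative term that drives acceleration.

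Several other ingredients are known. Iterating the extra-gradient prediction to a fixed point goes back to \citet{nemirovski}, and appears for multiplicative weights in \citet{pss}. The Poisson extension was used by \citet{dry}. Growing coordinates geometrically is standard in parallel algorithms \citep{ln}, and our warm start is a threshold greedy in the style of \citet{cq} and \citet{env}. Lemma~\ref{lem:demand} rests on the classical exchange property of polymatroids \citep{murota}. Our lower bound reveals one block per round, as in \citet{bs} and \citet{llv}. It hides the other blocks by symmetrization \citep{vondrak}, and links them as in the quadratic chain of \citet{nesterov}.

Section~\ref{sec:prelim} fixes the model. Section~\ref{sec:alg} presents the algorithm and its guarantees, and Section~\ref{sec:lower} the lower bound. Proofs that are omitted or sketched there are given in full in the appendix.

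\section{Setting and preliminaries}\label{sec:prelim}

\paragraph{Preliminaries.}
Inequalities, minima and logarithms of vectors are taken coordinatewise. A vector field is \emph{antitone} if each of its coordinates is nonincreasing in every argument. A matroid on $[n]$ with rank function $\rk$ has the polytope
\[
\cP=\{u\in\R^n_+ : u(S)\le \rk(S)\ \text{for all } S\subseteq[n]\}.
\]
A set $S$ is \emph{$u$-tight} if $u(S)=\rk(S)$. Tight sets are closed under union and intersection. For $g\ge0$ we write $\pn g=\max_{u\in\cP}\ip gu$. We delete all loops, so that $\one/n\in\cP$.

\paragraph{Setting.}
We maximize a monotone submodular $f:2^{[n]}\to\R_+$ over the independent sets. Let $O$ be an optimal set, $x^*$ its indicator vector, and $\OPT=f(O)$. After one round we may assume that $f(\emptyset)=0$ and $\max_i f(\{i\})=1$, so $\OPT\ge1$.

As usual in this model, we count rounds of queries to $f$. Access to the matroid and computation between rounds are free. With only an independence oracle, even finding a basis takes polynomially many rounds of matroid queries \citep{kuw}.

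For $x\in\R^n_+$, let $R(x)$ contain each $i$ independently with probability $1-e^{-x_i}$, and put $F(x)=\E f(R(x))$. Then
\[
\nabla_iF(x)=\E\big[f(R(x)\cup\{i\})-f(R(x))\big]\in[0,1].
\]
This gradient is antitone, so $F$ is concave along nonnegative directions. Given $x\in\cP$, randomized pipage or swap rounding returns, without querying $f$, an independent set whose expected value is at least the multilinear extension of $f$ at $x$ \citep{ccpv,cvz}. This value is at least $F(x)$, because $1-e^{-x_i}\le x_i$. So it suffices to maximize $F$ over $\cP$, and $F\le\OPT$ on $\cP$.

Fix $\eps\in(0,1/2]$, and set
\[
L=\lceil\log_2(2n/\eps)\rceil,\qquad \beta=2^{1-L},\qquad\text{so that } n\beta\le\eps .
\]

\begin{lemma}\label{lem:oracle}
One can sample an antitone field $\tn F:\R_+^n\to[\beta,1+\beta]^n$ such that, with probability at least $1-\eps$,
\begin{equation}\label{eq:oracle}
\nabla F(x)\le\tn F(x)\le\nabla F(x)+2\beta\one\qquad\text{for all }x\in\R^n_+ .
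\end{equation}
Its value at a point, or its average over a segment, can be computed in one round of $\mathrm{poly}(n,1/\eps)$ queries.
\end{lemma}

We sample this field once, and assume \eqref{eq:oracle} in the analysis.

\section{The algorithm}\label{sec:alg}

Continuous greedy repeats the update $x_t=x_{t-1}+hv_t$, where $v_t\in\cP$ maximizes $\ip{\nabla F(x_{t-1})}{\cdot}$. Our method, XGreedy, keeps the update and changes the choice of $v_t$. It starts from a point $x_0\in\tau\cP$ with $\tau\le1/2$, and uses the parameters
\begin{equation}\label{eq:params}
T=\Big\lceil \frac{10^5L}{\sqrt\eps}\Big\rceil,\quad h=\frac{1-\tau}T,\quad \delta=512h,\quad \kappa=(L+1)\delta,\quad \mu=20\kappa,\quad \frac1\theta=\frac1h+\frac12+\kappa .
\end{equation}
They satisfy $\mu\le1/2$ and $100h\mu L\le\eps$. We have not optimized the constants. There are three changes to describe.

\paragraph{An auxiliary online learner:}
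As in UniXGrad, a second sequence $y_t$ runs mirror ascent on gain vectors $g_t$, here with weights $\alpha_t=(1-\theta)^{T-t}$. Its geometry is set by the observed marginals $\omega=\tn F(x_0)$:
\[
D(u,y)=\sum_i\omega_i\, d(u_i,y_i),\qquad d(u,y)=u\ln(u/y)-u+y=\int_y^u\ln(t/y)\,dt .
\]

\paragraph{Gains that include the current move:}
The vector $g_t$ averages the gradient along a segment that tracks the move $v_t$. This makes each step accurate to second order in $h$.

\paragraph{Optimistic moves:}
The move $v_t$ responds to a prediction of these gains. The first prediction substitutes $y_{t-1}$ for the unknown move, as UniXGrad does, and we then refine it. The move is measured against the proximal value
\[
\Lambda(g,y)=\max_{u\in\cP}\big\{\ip gu-5\mu D(u,y)\big\}.
\]

\begin{algorithm}[H]
\caption{XGreedy}\label{alg:main}
\begin{algorithmic}[1]
\Require $\tau\le 1/2$ and $x_0\in\tau\cP$
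\State $\omega=\tn F(x_0)$,\quad $y_0=\beta\one$
\For{$t=1,\dots,T$}
\State $(v_t,g_t)=\textsc{Step}(x_{t-1},y_{t-1})$
\State $x_t=x_{t-1}+hv_t$
\State $y_t=\arg\max\{\alpha_t\ip{g_t}{u}-5\mu D(u,y_{t-1}) : u\in\cP,\ u\ge\beta\one\}$
\EndFor
\State \Return $x_T$
\end{algorithmic}
\end{algorithm}

Call a pair $(v,g)$ \emph{admissible} for $(x,y)$ if $v\in\cP$, $0\le g\le\omega$, and
\begin{equation}\label{eq:adm}
\OPT-F(x)\le\frac{F(x+hv)-F(x)}{\theta}+\ip g{x^*}-\Lambda(g,y)+9\eps .
\end{equation}
The next lemma is our counterpart of the regret-to-rate conversion of \citet{klbc}.

\begin{lemma}\label{lem:convert}
If every $(v_t,g_t)$ is admissible for $(x_{t-1},y_{t-1})$, then $x_T\in\cP$ and
\[
\OPT-F(x_T)\le(1-\theta)^T\big(\OPT-F(x_0)\big)+(5h\mu L+\eps)\pn\omega+9\eps .
\]
Moreover, $(1-\theta)^T\le e^{\tau-1+h\kappa}$.
\end{lemma}

Since $\mu=O(hL)$, the regret term is of order $L^2/T^2$. It remains to find admissible pairs quickly and to control $\pn\omega$.

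\subsection{A single step}

\paragraph{Bounding the optimum:}
The standard inequality is $\OPT\le F(x)+\ip{\nabla F(x)}{x^*}$. The following version lets each element separately take credit for a drop in its marginal beyond the end of a segment.

\begin{lemma}\label{lem:cert}
For all $p,w\in\R^n_+$,
\[
\OPT\le\int_0^1F(p+sw)\,ds+\sum_{i\in O}\min\Big\{\int_0^1\nabla_iF(p+sw)\,ds,\ \tfrac{15}{16}\nabla_iF(p)+\tfrac1{16}\nabla_iF(p+8w)\Big\}.
\]
\end{lemma}

\paragraph{Demands:}
Fix $y>0$. A \emph{valuation} is a family $\nu$ of bounded nonincreasing functions $\nu_i:(0,\infty)\to(0,\infty)$. Its \emph{demand} under caps $b>0$ is
\begin{equation}\label{eq:dem}
\Dem(\nu,b)=\arg\max_{u\in\cP,\ u\le b}\ \sum_i\int_0^{u_i}\nu_i(t)\,(y_i/t)^\mu\,dt .
\end{equation}
We write $\Dem(\nu)$ when there are no caps. The maximizer is unique by strict concavity. It is positive because the integrands are unbounded near $0$.

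\begin{lemma}\label{lem:demand}
(i) Let $b\le b'$, $u=\Dem(\nu,b)$ and $u'=\Dem(\nu,b')$. If $u_i<b_i$, then $u'_i\le u_i$.

(ii) If $|\ln\nu_i(t)-\ln\nu_i'(t)|\le\zeta$ for all $i$ and $t$, then $\|\ln\Dem(\nu)-\ln\Dem(\nu')\|_\infty\le2\zeta/\mu$.
\end{lemma}

\paragraph{Probes and labels:}
Within a step, write $\gamma(z)=\tn F(x+hz)$. The procedure grows a \emph{probe} $z$ from $0$. The probe is used only to learn marginals, and is discarded at the end of the step.

To \emph{raise} $z$ means to increase some coordinates simultaneously and then query $\gamma$ at the new point. Each newly covered interval $(z_i^{\rm old},z_i^{\rm new}]$ of element $i$ receives the \emph{label} $\gamma_i(z^{\rm new})$. By antitonicity, the labels of an element are nonincreasing.

Let $a\le2y$ be the probe after the first stage of Algorithm~\ref{alg:step}, and let $b\ge2y$ be the current caps. For a vector $M$, define
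\[
\nu[M]_i(t)=\begin{cases}
\text{the label of $i$ at $t$}, & t\in(0,a_i]\cup(2y_i,b_i],\\
M_i, & t\in(a_i,2y_i],\\
\nu[M]_i(b_i), & t>b_i .
\end{cases}
\]
At the end of each iteration of the second stage, every element is either \emph{locked}, with $z_i=b_i$, or \emph{free}, with $z_i=a_i<b_i=2y_i$. After that stage we put
\[
G_i(r)=\begin{cases}\int_0^1\gamma_i(z+sr)\,ds,& i\text{ free},\\ \text{the label of $i$ at $2y_i$},& i\text{ locked}.\end{cases}
\]
Finally, $\clip(v)$ is the coordinatewise projection of $v$ onto the box $[y/2,2y]$.

\begin{algorithm}[H]
\caption{\textsc{Step}$(x,y)$}\label{alg:step}
\begin{algorithmic}[1]
\Statex \emph{Stage 1: stabilize the marginals.}
\State Raise $z$ from $0$ to $\beta y$.
\State Repeat $L$ times: raise $z$ by doubling every $z_i$ with $\gamma_i(z)>e^\delta\gamma_i(4y)$.
\State Set $a=z$, $q=\gamma(a)$ and $b^0=2y$. Lock every $i$ with $a_i=2y_i$.
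\Statex \emph{Stage 2: search for replacements.}
\For{$l=1,\dots,L$}
\State $u^l=\Dem(\nu[q],b^{l-1})$ and $A_l=\{i:u_i^l>\frac34b_i^{l-1}\}$.
\State Obtain $b^l$ from $b^{l-1}$ by doubling the coordinates in $A_l$.
\State Lock every free $i$ with $i\in A_l$ or $\gamma_i(b^l+2y)<e^{-\delta}\gamma_i(b^{l-1}+2y)$.\label{ln:test}
\State Raise $z_i$ to $2y_i$ for the newly locked elements.\label{ln:lock}
\State Raise $z_i$ to $b^l_i$ for $i\in A_l$.\label{ln:double}
\EndFor
\Statex \emph{Stage 3: predict and refine.}
\State Set $r=y$. Repeat $L$ times: $M=G(r)$, \ $v=\Dem(\nu[M])$, \ $r=\clip(v)$.
\State $H=\frac{15}{16}\gamma(z)+\frac1{16}\gamma(b^L+2y)$.
\State \Return $v$ and $g=\min\{M,H\}$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:step}
Let $x\ge x_0$, and let $y\in\cP$ with $y\ge\beta\one$. Algorithm~\ref{alg:step} uses $O(L)$ rounds and returns a pair that is admissible for $(x,y)$.
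\end{theorem}

\begin{remark}
The order of lines~\ref{ln:lock} and~\ref{ln:double} prevents cascades. An element about to be hurt by new replacements enters the probe \emph{before} them, so it keeps nearly the value at which it was quoted. The search never has to replace it.
\end{remark}

\begin{proof}[Proof Sketch (Theorem~\ref{thm:step})]
The marginal of a free element varies by at most a factor $e^\kappa$ on every segment considered. By Lemma~\ref{lem:demand}(ii), Stage~3 is therefore a contraction. Let $v$ be the move at its fixed point, $\nu$ the corresponding valuation, and $V=\sum_i\int_0^{v_i}\nu_i$. Adding $v$ in the order in which the probe grew increases $F$ by essentially $hV$.

We apply Lemma~\ref{lem:cert} to the segment from $x+hz$ to $x+h(z+r)$. The average of $F$ there exceeds $F(x)$ by about $hV/2$, plus the cost of the probe. Two sources of slack cover that cost. Mass added because of a drop in marginals has a label that exceeds $g_i$ by a relative margin $\Omega(\delta)$. Mass added during the search is worth at most $O(L)$ times the part of $v$ that lies well above $y$, and the negative regularization term pays for that part. What remains is \eqref{eq:adm}.
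\end{proof}

\subsection{Round complexity}

At $x_0=0$, the quantity $\pn\omega$ can exceed $\OPT$ by a factor as large as the rank. Large marginals also allow fast progress, and this gives a warm start.

\begin{lemma}\label{lem:warm}
In $O(L^2)$ rounds one can compute $L+1$ pairs $(\tau,x_0)$ with $\tau\le1/2$ and $x_0\in\tau\cP$, at least one of which satisfies
\[
F(x_0)\ge(\tau-\eps)\OPT\qquad\text{and}\qquad\pn{\tn F(x_0)}\le20\,\OPT .
\]
\end{lemma}

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given a matroid on $n$ elements, a monotone submodular $f\ge0$ and $\eps\in(0,1/2]$, returns an independent set $S$ with
\[
\E f(S)\ge(1-1/e-\eps)\,\OPT .
\]
It makes $\mathrm{poly}(n,1/\eps)$ value queries in $O(\eps^{-1/2}\log^2(n/\eps))$ rounds.
\end{theorem}

\begin{proof}
Run Algorithm~\ref{alg:main} in parallel from all pairs of Lemma~\ref{lem:warm}. Round each result, and use one more round to select the best set. This takes $O(L^2+TL)$ rounds. For the good pair, $\OPT-F(x_0)\le(e^{-\tau}+\eps)\OPT$. Theorem~\ref{thm:step} and Lemma~\ref{lem:convert} then give
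\[
\OPT-F(x_T)\le\big(e^{-1+h\kappa}+\eps+100h\mu L+20\eps+9\eps\big)\OPT\le(1/e+32\eps)\,\OPT .
\]
The algorithm is well defined and its output is independent even if \eqref{eq:oracle} fails. That event costs at most $\eps\,\OPT$ in expectation. Replacing $\eps$ by $\eps/33$ completes the proof.
\end{proof}

\section{Lower bound}\label{sec:lower}

The dependence on $\eps$ in Theorem~\ref{thm:main} is optimal up to the logarithms.

\begin{theorem}\label{thm:lower}
There is a constant $c>0$ with the following property. For every $\eps\in(0,c)$ and $n\ge\eps^{-5}$, there are a partition matroid on $n$ elements and a distribution over monotone submodular functions such that every algorithm with at most $c/\sqrt\eps$ rounds and at most $\exp(n^{1/20})$ queries returns a set $S$ with
\[
\E[f(S)/\OPT]<1-1/e-\eps .
\]
\end{theorem}

\begin{proof}[Proof Sketch (Theorem~\ref{thm:lower})]
The blocks $B_0,\dots,B_m$ form a path. Their elements carry hidden signs, all positive in $B_0$. A planted solution has value close to $1$ and cannot be found. Any other typical basis has value $1-1/e$ minus a penalty, which is quadratic in the differences between the average signs of adjacent blocks. Each round exposes the signs of one more block. After $m-1$ rounds, the average sign of the output must therefore fall from $1$ in $B_0$ to about $0$ in $B_m$. This costs $\Omega(1/m^2)$.
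\end{proof}

\section{Discussion and Future Work}

For $n\ge\eps^{-5}$, the adaptive complexity of reaching $1-1/e-\eps$ over matroids is $\eps^{-1/2}$, up to a factor $O(\log^2n)$. Optimistic acceleration thus survives without concavity or smoothness, with diminishing returns and the exchange property taking their place. Our results concern rounds only, and the number of queries is a large polynomial. We leave three questions open.
\begin{itemize}
\item Can the same number of rounds be reached with $n\cdot\mathrm{poly}(\log n,1/\eps)$ queries?
\item Is the second logarithmic factor necessary?
\item Does the rate extend to general packing constraints? Lemma~\ref{lem:demand} does not hold for them.
\end{itemize}

\appendix

\section{Proofs for the oracle and the conversion}

\subsection{Proof of Lemma~\ref{lem:oracle}}

Draw $K$ vectors $\xi^1,\dots,\xi^K$ with independent standard exponential entries. Let $R_k(x)=\{i:\xi_i^k\le x_i\}$ and
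\[
\tn_iF(x)=\beta+\frac1K\sum_{k=1}^K\big[f(R_k(x)\cup\{i\})-f(R_k(x))\big].
\]
This field is antitone because $f$ is monotone and submodular. Along a segment, each $R_k$ changes at most $n$ times, at known locations. So one round gives the exact average.

Parametrize $x$ by $(1-e^{-x_i})_i\in[0,1]^n$. In these coordinates, $\nabla_iF$ is $1$-Lipschitz for the $\ell_1$ norm. Take a grid of mesh $\beta/(2n)$ and $K=\Theta(n\beta^{-2}\log(n/\beta))$. By Hoeffding's inequality and a union bound, with probability at least $1-\eps$ all empirical means at grid points are within $\beta/2$ of their expectations. Every other point lies between the lower and upper corners of a grid cell. By antitonicity, its error is at most $\beta$. \qed

\subsection{Proof of Lemma~\ref{lem:convert}}

Feasibility follows from $\tau+Th=1$. Let $\mathcal E_t=\OPT-F(x_t)$ and $\rho_t=\ip{g_t}{x^*}-\Lambda(g_t,y_{t-1})$. Condition \eqref{eq:adm} says that $\mathcal E_t\le(1-\theta)\mathcal E_{t-1}+\theta(\rho_t+9\eps)$. Since $\theta\sum_t\alpha_t\le1$,
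\[
\mathcal E_T\le(1-\theta)^T\mathcal E_0+\theta\sum_{t=1}^T\alpha_t\rho_t+9\eps .
\]
The point $x^\circ=(1-n\beta)x^*+\beta\one$ lies in $\cP$ and is at least $\beta\one$. The three-point inequality for the update of $y_t$, together with $\alpha_t\le1$, gives
\begin{align*}
\alpha_t\ip{g_t}{x^\circ}-5\mu D(x^\circ,y_{t-1})+5\mu D(x^\circ,y_t)
&\le\alpha_t\ip{g_t}{y_t}-5\mu D(y_t,y_{t-1})\\
&\le\alpha_t\Lambda(g_t,y_{t-1}).
\end{align*}
We also have $\ip{g_t}{x^*-x^\circ}\le\eps\pn\omega$ and $D(x^\circ,y_0)\le\ln(1/\beta)\ip\omega{x^\circ}\le L\pn\omega$. Summing over $t$ and using $\theta\le h$ yields $\theta\sum_t\alpha_t\rho_t\le(5h\mu L+\eps)\pn\omega$.

For the last claim, let $h'=h/(1+h\kappa)$. Then $1-\theta=\frac{1-h'/2}{1+h'/2}\le e^{-h'}$, and $Th'\ge1-\tau-h\kappa$. \qed

\section{Proofs for a single step}

\subsection{Proof of Lemma~\ref{lem:cert}}

Let $A\subseteq O$ consist of the elements for which the first term attains the minimum. Put $F_A(x)=\E f(R(x)\cup A)$. Submodularity and monotonicity give, for every $x$,
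\[
\OPT-\sum_{i\in O\setminus A}\nabla_iF(x)\le F_A(x)\le F(x)+\sum_{i\in A}\nabla_iF(x).
\]
Like $F$, the function $F_A$ is concave along $w$. Thus $F_A(p+sw)\ge(1-\frac s8)F_A(p)+\frac s8F_A(p+8w)$, and
\[
\int_0^1F_A(p+sw)\,ds\ge\tfrac{15}{16}F_A(p)+\tfrac1{16}F_A(p+8w).
\]
Apply the upper bound for $F_A$ on the left and the lower bound on the right. \qed

\subsection{Proof of Lemma~\ref{lem:demand}}

Write $\phi_i(t)=\nu_i(t)(y_i/t)^\mu$, and define $\phi_i'$ from $\nu'$ in the same way. In part (i), $\nu'=\nu$. In part (ii), $u$ and $u'$ denote the two uncapped demands. In both parts, suppose that $u_i'>u_i$ and that $u_i$ is below its cap.

Since $\phi_i>0$ and $u$ is optimal, some $u$-tight set contains $i$. Let $E$ be the smallest one, and let $E'$ be the largest $u'$-tight set that avoids $i$. Then
\[
u(E\setminus E')\ge\rk(E)-\rk(E\cap E')\ge\rk(E\cup E')-\rk(E')\ge u'(E\setminus E').
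\]
As $i\in E\setminus E'$ and $u_i<u_i'$, some $j\in E\setminus E'$ has $u_j>u_j'$.

Every $u$-tight set containing $i$ contains $j$, and every $u'$-tight set containing $j$ contains $i$. So a small amount can be moved from $j$ to $i$ in $u$, and from $i$ to $j$ in $u'$. Both moves respect the caps. Optimality gives, for the one-sided limits,
\[
\phi_i(u_i+)\le\phi_j(u_j-),\qquad \phi'_j(u'_j+)\le\phi'_i(u'_i-).
\]
Take $\zeta=0$ in part (i). Since valuations are nonincreasing,
\[
(u_i'/u_i)^\mu\,\phi_i'(u_i'-)\le e^{\zeta}\phi_i(u_i+)\le e^\zeta\phi_j(u_j-)\le e^{2\zeta}\phi_j'(u_j'+)\le e^{2\zeta}\phi_i'(u_i'-).
\]
Hence $\ln(u_i'/u_i)\le2\zeta/\mu$. In part (i) this is a contradiction. Part (ii) follows by symmetry. \qed

\subsection{Proof of Theorem~\ref{thm:step}}

Each of the $3L$ iterations uses $O(1)$ rounds. We have $v\in\cP$ by definition, and $0\le g\le\omega$ because $x\ge x_0$ implies $\gamma\le\omega$. It remains to prove \eqref{eq:adm}.

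From now on, $z$ is the final probe, $b=b^L$, and $Q=\nu[q]$ is formed with the final labels. On $(0,b_i^{l-1}]$, the function $Q_i$ agrees with the one used in iteration $l$. Thus $u^l=\Dem(Q,b^{l-1})$ for every $l$.

\paragraph{The search terminates.}
If $i\notin A_l$, its cap is slack and does not change. Lemma~\ref{lem:demand}(i) then gives $i\notin A_{l+1}$. Hence $A_1\supseteq A_2\supseteq\cdots$, and $b_i^{l-1}=2^ly_i$ for $i\in A_l$. Since $2^Ly_i\ge2$ and $u_i^L\le1$, the set $A_L$ is empty. All caps are therefore slack at $u^L$, and by concavity
\begin{equation}\label{eq:uL}
u^L=\Dem(Q)\le\tfrac34b .
\end{equation}

\paragraph{The prediction converges.}
An element that is free after Stage~1 failed a doubling test, so $q_i\le e^\delta\gamma_i(4y)=e^\delta\gamma_i(b^0+2y)$. If it is still free after iteration $l\ge0$, line~\ref{ln:test} gives
\begin{equation}\label{eq:stable}
\gamma_i(b^l+2y)\ge e^{-(l+1)\delta}q_i\ge e^{-\kappa}q_i .
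\end{equation}
If $i$ is locked in iteration $l$, its label in line~\ref{ln:lock} is taken at a point between $a$ and $b^{l-1}$. This label lies between $\gamma_i(b^{l-1}+2y)\ge e^{-\kappa}q_i$ and $q_i$.

Now let $r\in[y/2,2y]$ and $s\in[0,1]$. Then $a\le z+sr\le b+2y$, so $\gamma_i(z+sr)\in[e^{-\kappa}q_i,q_i]$ for every free $i$. It follows that $\nu[G(r)]$ is a valuation and that
\begin{equation}\label{eq:close}
e^{-\kappa}Q\le\nu[G(r)]\le Q .
\end{equation}

Suppose $r,r'\in[y/2,2y]$ and $\|\ln r-\ln r'\|_\infty\le\zeta$. For free $i$, let $m$ be the average of $\gamma_i(z+sr)$ over $s\in[0,e^{-\zeta}]$. Since $r'\ge e^{-\zeta}r$, we have $G_i(r')\le m$. On the other hand, convexity of the exponential gives
\[
G_i(r)\ge m\big(e^{-\zeta}+(1-e^{-\zeta})e^{-\kappa}\big)\ge m\,e^{-\kappa(1-e^{-\zeta})}\ge m\,e^{-\kappa\zeta}.
\]
For locked $i$, $G_i$ is constant. By symmetry, $\|\ln G(r)-\ln G(r')\|_\infty\le\kappa\zeta$.

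By Lemma~\ref{lem:demand}(ii), the map $r\mapsto\clip(\Dem(\nu[G(r)]))$ is thus a contraction in the logarithmic $\ell_\infty$ metric, with factor $2\kappa/\mu=1/10$. Let $\bar r$ be its fixed point, and put
\[
\nu=\nu[G(\bar r)],\qquad \bar v=\Dem(\nu),\qquad \bar g=\min\{G(\bar r),H\},\qquad V=\sum_i\int_0^{\bar v_i}\nu_i(t)\,dt .
\]
The final $v$ and $M$ are within logarithmic distance $10^{-L}$ of $\bar v$ and $G(\bar r)$. All their entries are at most $2$, so
\begin{equation}\label{eq:inexact}
\|v-\bar v\|_\infty\le\beta,\qquad\|g-\bar g\|_\infty\le\beta .
\end{equation}
Moreover, \eqref{eq:uL}, \eqref{eq:close} and Lemma~\ref{lem:demand}(ii) give
\begin{equation}\label{eq:vbar}
0.9\,u^L\le\bar v\le e^{0.1}u^L\le b .
\end{equation}

\paragraph{Bounding the gain.}
We move from $0$ to $\bar v$ in two parts. First, pass linearly through the points $\min\{z',\bar v\}$, where $z'$ runs over the successive probes. By antitonicity and \eqref{eq:oracle}, each piece of mass is added at a marginal of at least its label minus $2\beta$. This completes the locked coordinates, since $\bar v_i\le b_i=z_i$ for them.

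Second, follow $\min\{z+s\bar r,\bar v\}$ for $s\in[0,1]$. A free coordinate has $\bar v_i\le2y_i$, hence $\bar v_i\le\bar r_i$. It therefore reaches $\bar v_i$ after growing at a constant rate on an initial interval of $s$. The average of $\gamma_i(z+s\bar r)$ on that interval is at least $G_i(\bar r)$. Altogether,
\begin{equation}\label{eq:gain}
\frac{F(x+h\bar v)-F(x)}h\ge V-2\eps .
\end{equation}

\paragraph{Bounding the optimum.}
We have $8\bar r\ge4y$. Since $b_i=2y_i$ for free $i$ and $z_i=b_i$ for locked $i$, this gives $z+8\bar r\ge b+2y$. Lemma~\ref{lem:cert} with $p=x+hz$ and $w=h\bar r$, together with $\nabla F\le\tn F$, yields
\begin{equation}\label{eq:opt}
\OPT-F(x)\le\mathcal C+\ip{\bar g}{x^*},\qquad\text{where}\quad\mathcal C=\int_0^1F\big(x+h(z+s\bar r)\big)ds-F(x).
\end{equation}
For locked $i$ we used that $\bar g_i=H_i$, which holds because $H_i\le\gamma_i(z)\le G_i(\bar r)$.

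\paragraph{Bounding the proximal value.}
Define
\[
\Delta_i(u)=\int_{y_i}^u\nu_i(t)\big(1-(y_i/t)^\mu\big)\,dt\ \ge0 .
\]
Up to an additive constant, the objective in \eqref{eq:dem} equals $\sum_i\big[\int_0^{u_i}\nu_i-\Delta_i(u_i)\big]$. So $\bar v$ maximizes this sum over $\cP$. We claim that
\begin{equation}\label{eq:Delta}
\Delta_i(u)\le4\mu\,\omega_i\,d(u,y_i).
\end{equation}
For $u\ge y_i$, use $\nu_i\le\omega_i$ and $1-(y_i/t)^\mu\le\mu\ln(t/y_i)$. For $u<y_i$, use $(y_i/t)^\mu-1\le\mu\sqrt{y_i/t}\,\ln(y_i/t)$. The substitution $t=y_is^2$ gives
\[
\int_u^{y_i}\sqrt{y_i/t}\,\ln(y_i/t)\,dt=4y_i\int_{\sqrt{u/y_i}}^1\ln(1/s)\,ds\le4\,d(u,y_i),
\]
which proves \eqref{eq:Delta}.

Let $J$ be the set of locked elements outside $A_1$. Put $t_i=y_i/2$ for $i\in J$. Put $t_i=a_i/4$ for every other element that was doubled in Stage~1, and $t_i=0$ for the rest. In all cases $t_i\le y_i/2$. Let $\pi_i=\int_0^{t_i}\nu_i$. We claim that
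\begin{equation}\label{eq:premium}
\nu_i(t)\ge e^\delta\gamma_i(b+2y)\qquad\text{for }0<t\le t_i .
\end{equation}
If $i$ was doubled in Stage~1, its last successful test shows that all labels on $(0,a_i/2]$ exceed $e^\delta\gamma_i(4y)$. This covers all cases except that of an element of $J$ locked in some iteration $l$ of Stage~2. Such an element was locked by the second condition in line~\ref{ln:test}. Its labels on $(0,2y_i]$ are therefore at least $\gamma_i(b^{l-1}+2y)>e^\delta\gamma_i(b^l+2y)$. This proves \eqref{eq:premium}.

Every label of $i$ is at least $\gamma_i(z)$, so $\bar g_i\le\nu_i(t)$ for all $t$. For $t\le t_i$, the value $\nu_i(t)$ is a label, and \eqref{eq:premium} gives the stronger bound
\[
\bar g_i\le H_i\le\big(\tfrac{15}{16}+\tfrac1{16}e^{-\delta}\big)\nu_i(t)\le(1-\delta/32)\,\nu_i(t)=(1-16h)\,\nu_i(t).
\]
Consequently, for every $u\ge0$,
\[
\bar g_iu+16h\pi_i\le\int_0^u\nu_i+\mu\,\omega_i\,d(u,y_i).
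\]
For $u\ge t_i$ this follows by integration. For $u<t_i$ it follows from $16h\pi_i\le8h\omega_iy_i$ and $d(u,y_i)\ge d(y_i/2,y_i)\ge0.15\,y_i$. Summing over $i$, and using \eqref{eq:Delta} and the optimality of $\bar v$, we obtain
\begin{equation}\label{eq:prox}
\Lambda(\bar g,y)\le V-\sum_i\Delta_i(\bar v_i)-16h\sum_i\pi_i .
\end{equation}

\paragraph{Bounding the search.}
In this paragraph, an integral of $Q_i$ is zero when its upper limit is below its lower limit. Let
\[
S_l=\sum_{i\in A_l}b_i^{l-1}Q_i(b_i^{l-1}),\qquad X=\sum_i\int_{5y_i/4}^{u_i^L}Q_i(t)\,dt .
\]
We show that $S_l\le13X$ for every $l$. Fix $l$, put $\lambda=\frac58\,2^l\ge\frac54$, and define
\[
Y(u)=\sum_i\int_{\lambda y_i}^{u_i}Q_i(t)(y_i/t)^\mu\,dt .
\]
Let $k\ge l$. If $u_i^{k+1}>u_i^k$, then $u_i^k=b_i^{k-1}$ by Lemma~\ref{lem:demand}(i). In that case $i\in A_k$ and $u_i^k=2^ky_i\ge\lambda y_i$. So $\min\{u_i^k,\lambda y_i\}$ is nonincreasing in $k\ge l$. The same is then true of the part of the objective \eqref{eq:dem} below the thresholds $\lambda y_i$.

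The optimal value of \eqref{eq:dem} is nondecreasing in $k$, because the caps grow. Hence the remaining part $Y(u^k)$ is nondecreasing. For $i\in A_l$ we have $u_i^l-\lambda y_i\ge b_i^{l-1}/8$. Therefore
\[
\tfrac18\,2^{-l\mu}S_l\le Y(u^l)\le Y(u^L)\le\lambda^{-\mu}X ,
\]
and $S_l\le8(8/5)^\mu X\le13X$.

Next we charge $X$ to the negative term in \eqref{eq:prox}. Suppose $u_i^L>5y_i/4$. For $t\ge9y_i/8$ we have $1-(y_i/t)^\mu\ge\mu/9$. By \eqref{eq:close}, \eqref{eq:vbar} and the monotonicity of $Q_i$,
\[
\Delta_i(\bar v_i)\ge\frac{\mu e^{-\kappa}}9\int_{9y_i/8}^{0.9u_i^L}Q_i\ \ge\ \frac{\mu e^{-\kappa}}{10}\int_{5y_i/4}^{u_i^L}Q_i\ \ge\ \kappa\int_{5y_i/4}^{u_i^L}Q_i .
\]
All these elements have $\bar v_i>y_i$. Since $13(L+\frac32)h\le\kappa$, we conclude that
\begin{equation}\label{eq:search}
h\Big(\tfrac32S_1+\sum_{l=1}^LS_l\Big)\le\sum_{i:\ \bar v_i>y_i}\Delta_i(\bar v_i).
\end{equation}

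\paragraph{Bounding $\mathcal C$.}
By concavity along nonnegative directions, a raise from $z'$ to $z''$ contributes at most $h\ip{\gamma(z')}{z''-z'}$ to $\mathcal C$. The final segment contributes at most $\frac h2\ip{\gamma(z)}{\bar r}\le\frac h2\ip q{\bar r}$. We split these contributions into five groups.
\begin{enumerate}
\item The first raise, to $\beta y$, contributes at most $2h\beta n\le\eps$.
\item In Stage~1, doubling coordinate $i$ from the value $t$ contributes at most $ht\,\nu_i(t)\le2h\int_{t/2}^t\nu_i$. Over all doublings of $i$, the total is at most $2h\int_0^{a_i/2}\nu_i\le4h\int_0^{a_i/4}\nu_i\le4h\pi_i$.
\item For locked $i$, line~\ref{ln:lock} and the final segment together contribute at most $3hy_iq_i$. For $i\in J$ this is at most $12h\pi_i$, because $\nu_i\ge e^{-\kappa}q_i\ge q_i/2$ on $(0,2y_i]$. Over $i\in A_1$, the sum is at most $\frac32hS_1$.
\item Line~\ref{ln:double} contributes at most $hS_l$ in iteration $l$.
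\item For free $i$, the final segment contributes at most $\frac h2q_i\bar r_i$. If $\bar v_i\ge y_i/2$, then $\bar r_i=\bar v_i$, and this is at most $\frac h2e^\kappa\int_0^{\bar v_i}\nu_i$. Otherwise it equals $hq_iy_i/4$, which is at most $0.15\,\mu e^{-\kappa}q_iy_i\le\Delta_i(\bar v_i)$.
\end{enumerate}
The last case uses only elements with $\bar v_i<y_i/2$, and these do not appear in \eqref{eq:search}. Hence
\begin{equation}\label{eq:cost}
\mathcal C\le\frac h2e^\kappa V+16h\sum_i\pi_i+\sum_i\Delta_i(\bar v_i)+\eps .
\end{equation}

\paragraph{Final bound.}
Add \eqref{eq:prox} and \eqref{eq:cost}. The sums cancel, and $1+he^\kappa/2\le h/\theta$. Thus $\mathcal C+\Lambda(\bar g,y)\le(h/\theta)V+\eps$. With \eqref{eq:gain}, \eqref{eq:opt} and $h/\theta\le2$, this gives
\[
\OPT-F(x)\le\frac{F(x+h\bar v)-F(x)}\theta+\ip{\bar g}{x^*}-\Lambda(\bar g,y)+5\eps .
\]
By \eqref{eq:inexact}, replacing $\bar v$ by $v$ changes the right side by at most $2\eps$. Replacing $\bar g$ by $g$ changes it by at most another $2\eps$. This proves \eqref{eq:adm}. \qed

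\section{Proof of the warm start}

\begin{proof}[Proof of Lemma~\ref{lem:warm}]
Fix $\eta\in(0,1]$ and start from $u=0$. For each level $k=0,\dots,L-1$, repeat the following $L$ times. Query $\tn F(\eta(2u+\beta\one))$. Then increase the coordinates whose answer is at least $2^{-k}$, up to a maximal point $u'\in\cP$ with $u'\le2u+\beta\one$.

Let $u^{(k)}$ be the point after level $k$, and $u_\eta$ the final point. Put $p_\eta=\eta(2u_\eta+\beta\one)\in3\eta\cP$ and $E_k=\{i:\tn_iF(p_\eta)\ge2^{-k}\}$. Then $E_{L-1}=[n]$.

An element of $E_k$ passed all $L$ tests of level $k$. If it lay in no $u^{(k)}$-tight set, maximality would have raised it to at least $(2^L-1)\beta>1$, which is impossible. So $E_k$ is contained in a tight set, and $\|u^{(k)}\|_1\ge\rk(E_k)\ge w(E_k)$ for every $w\in\cP$.

Mass added at level $k$ has marginal at least $2^{-k}-2\beta$. With $u^{(-1)}=0$ and $E_{-1}=\emptyset$, summation by parts gives
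\[
\frac{F(\eta u_\eta)}\eta+2\eps\ge\sum_k2^{-k}\big(\|u^{(k)}\|_1-\|u^{(k-1)}\|_1\big)\ge\sum_k2^{-k}w(E_k\setminus E_{k-1})\ge\frac12\ip{\tn F(p_\eta)}w .
\]
Writing $s_\eta=\pn{\tn F(p_\eta)}$, we have shown that
\begin{equation}\label{eq:greedy}
F(\eta u_\eta)\ge\eta\,(s_\eta/2-2\eps).
\end{equation}

Run this procedure in parallel for $\eta=2^{-3},\dots,2^{-L-4}$. For each of these values except the last, output
\[
\tau=4\eta,\qquad x_0=p_\eta+\tfrac\eta2u_{\eta/2}\in\tau\cP .
\]
Since $F\le\OPT$ on $\cP$, inequality \eqref{eq:greedy} gives $s_{1/8}\le20\,\OPT$. Take the smallest $\eta\ge2^{-L-3}$ in the list with $s_\eta\le20\,\OPT$. By antitonicity, $\pn{\tn F(x_0)}\le20\,\OPT$.

If $\eta=2^{-L-3}$, then $\tau\le\eps$ and the claim about $F(x_0)$ is trivial. Otherwise $s_{\eta/2}>20\,\OPT$, and \eqref{eq:greedy} gives $F(x_0)\ge\frac\eta2(10\,\OPT-2\eps)\ge\tau\,\OPT$.
\end{proof}

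\section{Proof of Theorem~\ref{thm:lower}}

Notation in this appendix is local, and $\eps$ is below a sufficiently small absolute constant.

\paragraph{The instance.}
Let $c_0\in(0,1/2]$ be an absolute constant, fixed below. Put
\[
m=\Big\lfloor\sqrt{\frac{c_0}{1000\eps}}\Big\rfloor,\quad A=2\ln\frac1\eps,\quad p=\frac\eps{4A},\quad N=\Big\lfloor\frac n{m+1}\Big\rfloor,\quad k=\Big\lfloor\frac{pN}4\Big\rfloor .
\]
There are blocks $B_0,\dots,B_m$ of size $N$, and an independent set takes at most $k$ elements from each. Leftover elements are unconstrained and have no value.

Elements of $B_0$ have sign $+1$. Elements of the other blocks have independent uniform signs. Independently, each element is marked with probability $p$. It is \emph{planted} if it is marked and positive.

For a set $S$, let $s_j$, $\sigma_j$ and $o_j$ be the size, the sum of signs, and the number of planted elements of $S\cap B_j$, each divided by $k$. For the pair of blocks $(j-1,j)$, define
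\[
a=\frac{s_{j-1}+s_j}2,\quad d=\frac{\sigma_{j-1}-\sigma_j}4,\quad o=\frac{o_{j-1}+o_j}2,\quad o^\pm=o\pm\frac{o_{j-1}-o_j}4 .
\]
These are linear forms in six masses: the negative, positive unplanted, and planted mass of each of the two blocks. The forms $o$, $o^\pm$, $a-o$ and $a\pm d-o^\pm$ have nonnegative coefficients.

Let $\psi(t)=e^{-t}$ for $t\le3\eps$, and $\psi(t)=e^{-3\eps}\max\{1+3\eps-t,0\}$ otherwise. Put $C(t,o)=e^{o-t}\psi(o)\le e^{-t}$. Fix a smooth $\chi:\R\to[0,1]$ that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Define
\begin{align*}
Z&=e^{-a}\chi(o/\eps)\chi(d/\eps)(\cosh d-1),\\
U_j&=(1-c_0)C(a,o)-c_0Z+\frac{c_0}2\big(C(a+d,o^+)+C(a-d,o^-)\big),\\
f(S)&=\frac1m\sum_{j=1}^m\min\{1-U_j,\ 1-\eps\}.
\end{align*}
Then $f(\emptyset)=0$.

\paragraph{Submodularity.}
Call a continuous function of the six masses \emph{decaying} if it is nonincreasing and each coordinate increment is nondecreasing in all six masses. This property is local, because increments can be subdivided. It is preserved by sums and by products of nonnegative functions. Since $\psi$ is nonnegative, convex and nonincreasing, the three terms involving $C$ are decaying.

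It remains to check $(1-c_0)C(a,o)-c_0Z$. On $\{o>2\eps\}$ we have $Z=0$. On $\{o<3\eps\}$ we have $C(a,o)=e^{-a}$. All its first partial derivatives equal $-e^{-a}/2$, and all its second partial derivatives equal $e^{-a}/4$.

On the support of $Z$, we have $\cosh d-1=O(\eps^2)$ and $\sinh d=O(\eps)$. Hence the first and second partial derivatives of $Z$ are $O(e^{-a})$, with a constant that depends only on $\chi$. For $c_0$ small enough, $U_j$ is therefore decaying. Thus $1-U_j$ is a monotone submodular set function. Truncation and averaging preserve this property.

\paragraph{Indistinguishability.}
Let
\[
\bar U(a,d)=e^{-a}\big(1+c_0(1-\chi(d/\eps))(\cosh d-1)\big).
\]
If $o_{j-1},o_j\le\eps$, then $U_j=\bar U(a,d)$. If $|d|\le\eps$, then $\bar U(a,d)=\bar U(a,0)$. Since $|d|\le a/2$, both $U_j$ and $\bar U$ are at most $e^{-a/2}$. So both are truncated when $a\ge A$.

Call $S$ \emph{$t$-typical} if $|\sigma_j|\le\eps$ for all $j\ge t$, and $o_j\le\eps$ for all $j$ with $s_j\le2A$. Write $a_j,d_j$ for the forms of the $j$th pair. The observations above show that every $t$-typical set satisfies
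\[
f(S)=f_t(S):=\frac1m\sum_{j=1}^m\min\big\{1-\bar U(a_j,\,d_j\mathbf 1_{j\le t}),\ 1-\eps\big\}.
\]
The function $f_t$ depends only on the signs in $B_1,\dots,B_t$.

Consider an algorithm with $m-1$ rounds, and fix its random bits. Complete its output to a basis by a fixed rule, which cannot decrease the value. Treat this basis as a query of round $m$.

Simulate the algorithm by answering round $t$ with $f_t$. In the simulation, the queries of round $t$ are independent of all marks and of the signs in $B_t,\dots,B_m$. For one such query, Hoeffding's inequality gives
\[
\Pr(|\sigma_j|>\eps)\le2\exp\big(-\eps^2k^2/(2N)\big)\qquad(j\ge t).
\]
If $s_j\le2A$, the expected number of marks in $S\cap B_j$ is at most $\eps k/2$. A Chernoff bound then gives $\Pr(o_j>\eps)\le e^{-\eps k/6}$. Similarly, a block has fewer than $k$ planted elements with probability at most $e^{-k/4}$.

We have $N=\Omega(n\sqrt\eps)$, $k=\Omega(\eps N/\ln(1/\eps))$ and $\eps\ge n^{-1/5}$. So all three probabilities are $\exp(-\Omega(n^{1/10}/\ln^2n))$. By a union bound, with probability at least $1-\eps$, every query is typical for its round and every block has at least $k$ planted elements. On this event, the simulation coincides with the true run, by induction on $t$.

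\paragraph{Final bound.}
On the same event, a basis with $k$ planted elements in each block has $U_j=\psi(1)\le3\eps$ for every $j$. Thus $\OPT\ge1-3\eps$.

The output has $a_j=1$ for all $j$, with $\sigma_0=1$ and $|\sigma_m|\le\eps$. Hence $\sum_j|d_j|\ge1/5$, and $\frac1m\sum_jd_j^2\ge1/(25m^2)$ by the Cauchy--Schwarz inequality. Since $\bar U(1,d)\ge e^{-1}\big(1+c_0(d^2-4\eps^2)/2\big)$,
\[
f(S)\le1-\frac1e-\frac{c_0}{2e}\Big(\frac1{25m^2}-4\eps^2\Big)\le1-\frac1e-6\eps .
\]
So $f(S)/\OPT\le1-1/e-4\eps$ with probability at least $1-\eps$, and $\E[f(S)/\OPT]\le1-1/e-3\eps$. Finally, $m-1\ge c/\sqrt\eps$ when $c$ is small enough. \qed

\end{document}
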